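# Power-law lower bounds on Lyapunov exponents of stochastic Galerkin fluids without projective hypoellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a quadratic system that conserves energy and volume, with damping $\varepsilon$ and additive noise $\sqrt\varepsilon$. We prove that its top Lyapunov exponent is at least $c\varepsilon^\alpha$, with an explicit $\alpha<1$. We assume only the ordinary Hörmander condition and the absence of linear first integrals. The best previous bound was $\lambda/\varepsilon\to\infty$, under a Hörmander condition on the projective bundle. As a consequence, the cubic and spherical Galerkin truncations of the three-dimensional stochastic Navier–Stokes equations are chaotic at small viscosity. For Lorenz 96 we obtain $\alpha=3/7$ in every dimension $n\ge4$. The proof also shows that Langevin dynamics in anharmonic polynomial potentials is chaotic at high temperature, for any number of particles.

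## 1. Introduction

An *Euler-like system* is an equation on $\mathbb R^n$ of the form
$$dx_t=\big(B(x_t)-\varepsilon Ax_t\big)\,dt+\sqrt\varepsilon\sum_{k=1}^r e_k\,dW^k_t. \tag{1}$$
Here $B(x)=B(x,x)$ for a symmetric bilinear map with $x\cdot B(x)=0$ and $\operatorname{div}B=0$. The matrix $A$ is symmetric positive definite, and the $e_k$ are nonzero constant vectors. Let $\Phi_t$ be the derivative of $x_t$ with respect to $x_0$. In the stationary regime the top Lyapunov exponent is $\lambda=\lim_{t\to\infty}t^{-1}\log\|\Phi_t\|$.

### Previous results

Bedrossian, Blumenthal and Punshon-Smith [BBP, Theorem C] proved that $\lambda/\varepsilon\to\infty$ as $\varepsilon\to0$. They assume that the lift of (1) to the sphere bundle satisfies Hörmander's condition uniformly in $\varepsilon$ and has a unique stationary density. Their argument gives no rate. They verified the hypothesis for Lorenz 96 with $n\ge7$. Bedrossian and Punshon-Smith [BP] verified it, with computer assistance, for the two-dimensional Galerkin–Navier–Stokes equations with cutoff $N\ge392$.

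These papers leave three problems open.

1. Prove a bound $\lambda\gtrsim\varepsilon^{\alpha}$ with $\alpha<1$ [BBP, §1.3].
2. Prove chaos for three-dimensional Galerkin–Navier–Stokes, and for small cutoffs in two dimensions [BP, §1.3].
3. Treat weakly dissipative many-particle systems [BBP, §1.3].

Sharp asymptotics are known in other settings. Hairer and Stacy [HS] treat exponents transverse to an invariant subspace on which the motion is an Ornstein–Uhlenbeck process, so their forcing is not hypoelliptic. Baxendale and Goukasian [BG] and Baxendale [Ba1, Ba2] treat planar systems. For the untruncated Navier–Stokes equations, positivity of $\lambda$ is open; see [PR].

### New results

We solve the first two problems, and the third for polynomial potentials at high temperature.

Write $[U,V]=DV\,U-DU\,V$. Let $\mathcal D_j(x)$ be the span of the values at $x$ of the brackets
$$[Z_1,[Z_2,\dots,[Z_i,[e_k,B]]\dots]],\qquad i\ge0,\quad Z_1,\dots,Z_i\in\{B,e_1,\dots,e_r\},$$
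that contain at most $j$ noise letters $e_\bullet$ in total. The number of letters $B$ is unrestricted. By the Jacobi identity, every iterated bracket with at least one $B$ and between $1$ and $j$ noise letters takes values in $\mathcal D_j$.

We call integers $1\le d\le m$, with $m\ge2$, *depths* if
$$\mathcal D_d(x)=\mathbb R^n\ \text{ for some }x,\qquad \mathcal D_m(x)=\mathbb R^n\ \text{ for all }x.$$

**Theorem 1.** *Assume:*

- **(H1)** *The Lie algebra generated by $B,e_1,\dots,e_r$ has rank $n$ at the origin.*
- **(H2)** *The values of $B$ span $\mathbb R^n$; that is, $B$ has no nonzero linear first integral.*

*Then (1) has a unique stationary measure, and depths $d,m$ exist. There are $c,\varepsilon_0>0$ such that*
$$\lambda\ge c\,\varepsilon^{\alpha}\quad(0<\varepsilon\le\varepsilon_0),\qquad \alpha=1-\frac{2}{m(d+1)}.$$
*If $A=I$, one can take $\alpha=\dfrac{3d}{3d+4}$. If the $e_k$ span $\mathbb R^n$, one can take $d=m=2$.*

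Hypothesis (H2) cannot be dropped. For $B(x)=(x_2x_3,-x_1x_3,0)$ and $A=I$, one has $\lambda=-\varepsilon$ for every forcing.

**Corollary 2.** *The following bounds hold for all small $\varepsilon$.*

**(a)** *Consider the Navier–Stokes equations on $(\mathbb R/2\pi\mathbb Z)^2$ or $(\mathbb R/2\pi\mathbb Z)^3$. Truncate to wave vectors $0<|k|_\infty\le N$ with $N\ge2$, or to $0<|k|\le N$ with $N\ge3$. Every forcing satisfying (H1) gives $\lambda\ge c\varepsilon^\alpha$ for some $\alpha<1$. It suffices to force all modes with $|k|^2\le2$. If all modes are forced, then $\lambda\ge c\varepsilon^{2/3}$.*

**(b)** *For Lorenz 96 in any dimension $n\ge4$, with two adjacent coordinates forced, $\lambda\ge c\varepsilon^{3/7}$.*

**(c)** *For the Sabra model with $N\ge3$ shells and the first two shells forced, $\lambda\ge c\varepsilon^\alpha$ for some $\alpha<1$.*

A mode is *forced* if the corresponding real subspace lies in the span of the $e_k$. The models are written out in Section 6.

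**Theorem 3.** *Let $U$ be a polynomial on $\mathbb R^N$ of degree $J\ge4$ whose top homogeneous part is positive away from $0$. There are $c,\Theta_0>0$ such that, for all $\Theta\ge\Theta_0$ and $0<\gamma\le1$, the Langevin equation*
$$dq=p\,dt,\qquad dp=-\nabla U(q)\,dt-\gamma p\,dt+\sqrt{2\gamma\Theta}\,dW$$
*has top Lyapunov exponent $\lambda\ge c\,\gamma\,\Theta^{1/(J(J-1))}$.*

This covers the double-well oscillator, $\phi^4$ lattices, and Fermi–Pasta–Ulam–Tsingou chains with fixed ends and positive quartic coefficient.

All constants depend on the system, including its dimension. We do not claim that the exponents are optimal.

### The idea

We adapt the method of Baxendale's paper on the Hopf bifurcation [Ba1]. He rescales the two components of a shear, following Pinsky and Wihstutz [PW]. He then regularizes the resulting singular function and uses it as a test function for the stationary projective process. This is a form of the adjoint method of [APW].

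In (1), let a covector $\xi$ follow the adjoint linearized flow of $B$. Then $a=\xi\cdot x$ and $b=\xi\cdot B(x)$ satisfy
$$\dot a=-b,\qquad \dot b=0,$$
however complicated the flow is. This is the dual form of the shear between energy shells used in [BBP]. Our test function is a regularization of $Tab/(a^2+T^2b^2)$ with $T$ large. It shows that $|b|\lesssim1/T$ with positive probability.

On the other hand, if $\lambda$ is small, the Fisher information formula of [BBP] says that the stationary measure is regular in the forced directions. We show that this prevents $b$ from being so small. Only brackets on $\mathbb R^n$ enter, because we only examine the functions $\xi\cdot V(x)$.

## 2. A general theorem

Let $B$ now be any polynomial vector field on $\mathbb R^n$, and let $e_1,\dots,e_r$ be nonzero constant vectors. Assume:

- **(A1)** $B$ has a polynomial first integral $H$ with $H(x)\to\infty$ as $|x|\to\infty$.
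- **(A2)** There is a linear vector field $x\mapsto Yx$ with $[B,Y]=-B$, and $Y$ maps $\operatorname{span}\{e_k\}$ into itself.
- **(A3)** Depths $d,m$ exist.

Consider a family of non-explosive equations
$$dx_t=X(x_t)\,dt+\sqrt\varepsilon\sum_k e_k\,dW_t^k,\qquad X=B+\delta R,\qquad 0<\varepsilon\le\delta\le1,$$
each with an ergodic stationary probability measure $\mu$. The data $\varepsilon,\delta,R,\mu$ vary within the family. Assume:

- **(A4)** The fields $R$ are polynomial, with uniformly bounded degrees and coefficients, and $|\operatorname{div}X|\le C_0\varepsilon$ for a fixed $C_0>0$. Each equation satisfies the parabolic Hörmander condition. Each $\mu$ has finite moments of all orders, and the measures $\mu$ form a tight family.

We speak of the *scalar case* if $B$ is homogeneous, $\delta=\varepsilon$ and $R(x)=-x$.

By Kingman's theorem, $\lambda$ exists almost surely and equals $\lim t^{-1}\mathbb E\log\|\Phi_t\|$.

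**Theorem 4.** *There are $c,\delta_0>0$ such that every member of the family with $\delta\le\delta_0$ satisfies*
$$\lambda\ge c\,\varepsilon\,\delta^{-2/(m(d+1))}.$$
*In the scalar case, $\lambda\ge c\,\varepsilon^{3d/(3d+4)}$.*

Sections 3–5 prove this. Constants $c,C$ are uniform over the family, and do not depend on the parameters $K,\kappa,T$ introduced below. Define $\ell\in(0,1]$ by
$$\ell^{-2}=1+2nC_0+2n^2\max(\lambda,0)/\varepsilon. \tag{2}$$
Our task is to bound $\ell$ from above.

## 3. Regularity in the forced directions

For vector fields $Z,V$, put
$$\hat Z=Z(x)\cdot\nabla_x-\big(DZ(x)^{\mathsf T}\xi\big)\cdot\nabla_\xi,\qquad P_V(x,\xi)=\xi\cdot V(x).$$
Write $\partial_k=\hat e_k=e_k\cdot\nabla_x$. Direct differentiation gives
$$\hat ZP_V=P_{[Z,V]}. \tag{3}$$

We identify functions on $M=\mathbb R^n\times S^{n-1}$ with functions homogeneous of degree zero in $\xi$. Thus $\hat Z$ also defines a vector field on $M$. The process $(x_t,\Phi_t^{-\mathsf T}\xi/|\Phi_t^{-\mathsf T}\xi|)$ on $M$ has generator
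$$\mathcal L=\hat X+\frac\varepsilon2\sum_k\partial_k^2.$$

The next lemma is an inequality form of the Fisher information identity [BBP, Theorem A]. It needs no hypoellipticity on $M$.

**Lemma 5.** *There is a stationary probability measure $\nu$ for $\mathcal L$, with marginal $\mu$, such that*
$$\Big|\int\partial_k\varphi\,d\nu\Big|\le\ell^{-1}\|\varphi\|_{L^2(\nu)}\qquad(\varphi\in C_c^\infty(M),\ 1\le k\le r). \tag{4}$$
*The same inequality holds for $\mu$ on $\mathbb R^n$, with $\sqrt{2C_0}$ in place of $\ell^{-1}$.*

*Proof.* Put $\Lambda(x,\xi)=-\xi\cdot DX(x)\xi$ on $M$. For a matrix $Q$, the field $Q\xi-(\xi\cdot Q\xi)\xi$ on the sphere has divergence $\operatorname{tr}Q-n\,\xi\cdot Q\xi$. Hence $\operatorname{div}_M\hat X=-n\Lambda$.

For $\tau>0$, let $\mathcal A=\frac\varepsilon2\sum_k\partial_k^2+\tau\Delta_{S^{n-1}}$. The diffusion generated by $\hat X+\mathcal A$ has the same $x$-component as before. By the Krylov–Bogolyubov argument it has a stationary measure $\nu_\tau$ with marginal $\mu$. It satisfies Hörmander's condition, because the $x$-process does and all spherical directions are forced. So $\nu_\tau$ has a smooth density $f\ge0$ [Hö]. Write
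$$\Gamma(f)=\frac\varepsilon2\sum_k(\partial_kf)^2+\tau|\nabla_\xi f|^2.$$

Take $\psi\in C_c^\infty(0,\infty)$ with $0\le\psi\le1$, and set
$$\psi_1(s)=\int_0^s\psi,\qquad \psi_2(s)=\int_0^s\frac{\psi(u)}u\,du,\qquad \psi_3(s)=\int_0^s\psi_2.$$
Let $\zeta(x)$ be a smooth cutoff to a ball of radius $\varrho$. Stationarity gives $\int f\,(\hat X+\mathcal A)(\zeta\psi_2(f))=0$. Integration by parts turns this into
$$\int\zeta\psi(f)\frac{\Gamma(f)}f=n\int\zeta\psi_1(f)\Lambda+\int\big(f\psi_2(f)-\psi_1(f)\big)X\cdot\nabla\zeta+\int\psi_3(f)\,\mathcal A\zeta.$$
The functions $\psi_1(f)$, $f\psi_2(f)$ and $\psi_3(f)$ are bounded by a multiple of $f$. Since $\mu$ has all moments, the last two integrals vanish as $\varrho\to\infty$. Letting $\psi\uparrow1$ then gives
$$\int_{\{f>0\}}\frac{\Gamma(f)}f= n\int\Lambda\,d\nu_\tau.$$
Since $\nabla f=0$ on $\{f=0\}$, the Cauchy–Schwarz inequality yields
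$$\Big|\int\partial_k\varphi\,d\nu_\tau\Big|^2\le\frac{2n}\varepsilon\int\Lambda\,d\nu_\tau\int\varphi^2\,d\nu_\tau. \tag{5}$$

Let $\nu$ be a weak limit point of $\nu_\tau$ as $\tau\to0$. The diffusions converge in law, locally uniformly in the starting point, so $\nu$ is stationary for $\mathcal L$. The marginal $\mu$ is fixed, so $\Lambda$ is uniformly integrable and (5) passes to the limit.

Finally, $\|\Phi_t^{-1}\|\le\|\Phi_t\|^{n-1}/|\det\Phi_t|$. Starting from $\nu$, we get
$$t\int\Lambda\,d\nu=\mathbb E\log|\Phi_t^{-\mathsf T}\xi|\le(n-1)\,\mathbb E\log\|\Phi_t\|+C_0\varepsilon t.$$
Thus $\int\Lambda\,d\nu\le(n-1)\lambda+C_0\varepsilon$, and (4) follows from (2).

For $\mu$, make the same computation on $\mathbb R^n$, with $-\operatorname{div}X\le C_0\varepsilon$ in place of $n\Lambda$. ∎

**Lemma 6.** *Let $P(x,\xi)$ be a polynomial of degree at most $N$ in $x$. For all $\kappa>0$, with the convention $0/0=0$,*
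$$\int\frac{\kappa^2(\partial_kP)^2}{P^2+\kappa^2(\partial_kP)^2}\,d\nu\le 4N^2\frac\kappa\ell.$$
*For polynomials $P(x)$, the same holds for $\mu$ with $\sqrt{2C_0}$ in place of $\ell^{-1}$.*

*Proof.* Call the integrand $g$, and restrict it to a line $s\mapsto(x+se_k,\xi)$. If $P$ is constant on the line, then $g=0$ there. Otherwise let $\Sigma$ be the set of real parts of the roots of $P$ as a polynomial in $s$. Then $|\partial_kP/P|\le N/\operatorname{dist}(s,\Sigma)$, so
$$\int_{\mathbb R}g\,ds\le N\int_{\mathbb R}\min(1,\kappa^2N^2/s^2)\,ds=4N^2\kappa.$$

Let $g_0\in C_c^\infty(M)$ satisfy $0\le g_0\le g$, and put $\varphi(x,\xi)=\int_{-\infty}^0g_0(x+se_k,\xi)\,ds$. Then $\varphi$ is smooth, $0\le\varphi\le4N^2\kappa$, and $\partial_k\varphi=g_0$. Apply (4) to $\zeta\varphi$ and remove the cutoff $\zeta$. This gives $\int g_0\,d\nu\le4N^2\kappa/\ell$. Since $g$ is lower semicontinuous, it is an increasing limit of such functions $g_0$. The proof for $\mu$ is the same. ∎

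**Lemma 7.** *Let $\mu_0$ be a weak limit of the measures $\mu$ along a sequence with $\delta\to0$. Then $\mu_0(P=0)=0$ for every nonzero polynomial $P(x)$.*

*Proof.* We first show that, for every polynomial $P$ and every $Z\in\{B,e_1,\dots,e_r\}$,
$$\mu_0(P=0,\ Z\cdot\nabla P\ne0)=0. \tag{6}$$

The inequality for $\mu$ in Lemma 5 passes to $\mu_0$. Hence so does Lemma 6, and letting $\kappa\to0$ gives (6) for $Z=e_k$.

Stationarity gives $\int B\cdot\nabla\varphi\,d\mu_0=0$ for all $\varphi\in C_c^\infty$. The flow of $B$ is complete by (A1), so it preserves $\mu_0$. For $Z=B$, each orbit meets the set in (6) only at isolated times. Fubini's theorem gives (6).

By iterating (6), we find that at $\mu_0$-almost every point of $\{P=0\}$, $V\cdot\nabla P=0$ for every bracket $V$. By (A3), $\nabla P=0$ at these points. The lemma follows by induction on the degree of $P$. ∎

## 4. The function $\xi\cdot B$ is rarely small

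### A weighted family of brackets

Let $\mathcal V_0=\{B\}$. For $1\le j\le m$, define a finite list $\mathcal V_j$ as follows. For each $U\in\mathcal V_{j-1}$ and each $k$, include the *chain*
$$[e_k,U],\quad \operatorname{ad}_B[e_k,U],\quad\dots,\quad \operatorname{ad}_B^{\,i}[e_k,U].$$
Choose $i$ so that the next bracket is a combination of these with polynomial coefficients. This is possible because the module $\mathbb R[x]^n$ is Noetherian.

Let $\mathcal M_j$ be the $\mathbb R[x]$-module generated by $\mathcal V_1,\dots,\mathcal V_j$. The Leibniz rule gives $[B,\mathcal M_j]\subset\mathcal M_j$, and $[e_k,\mathcal M_j]\subset\mathcal M_{j+1}$ for $j<m$. Hence the values of $\mathcal V_1,\dots,\mathcal V_j$ span $\mathcal D_j(x)$ at every $x$.

Fix a smooth, compactly supported function $\chi=\chi_0(H)$ with $0\le\chi\le1$ and $\int\chi^2d\mu\ge\frac12$ throughout the family. Then $\hat B\chi=0$. Write
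$$\langle G\rangle=\int\chi^2G\,d\nu,\qquad\|G\|=\langle G^2\rangle^{1/2}.$$
All pointwise estimates below are for $x\in\operatorname{supp}\chi$ and $|\xi|=1$.

For $0<\kappa\le1$, define
$$y_V=\kappa^jP_V\quad(V\in\mathcal V_j),\qquad b=y_B=P_B,$$
$$h^2=\sum_{j=1}^m\sum_{V\in\mathcal V_j}y_V^2,\qquad S^2=b^2+h^2,\qquad\Psi=\frac{h^2}{S^2}.$$
We write $h_\kappa$ and $\Psi_\kappa$ when the dependence on $\kappa$ matters. By (A3), (3) and the construction,
$$h\ge c_0\kappa^m,\qquad \hat Bb=0,\qquad|\hat By_V|\le Ch,\qquad\kappa|\partial_ky_V|\le Ch,\qquad|\hat Ry_V|\le C, \tag{7}$$
for all $V$ in $\mathcal V_0,\dots,\mathcal V_m$ and some $c_0>0$. For the fourth estimate, note that $\kappa\partial_ky_V=y_{[e_k,V]}$ when $j<m$, and $\kappa\partial_ky_V=O(\kappa^{m+1})$ when $j=m$.

In the scalar case all the brackets are homogeneous. For a homogeneous field $V$ we then have
$$\hat RP_V=(1-\deg V)P_V. \tag{8}$$

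### The adjoint inequality

Let $K\ge1$ be a constant, to be fixed in Proposition 8, and assume $\delta\le1/K$. Call $\kappa$ *admissible* if
$$\kappa\le\ell,\qquad\kappa^3\ell\ge\varepsilon^2,\qquad\kappa^m\ge K\delta. \tag{9}$$
In the scalar case we omit the last condition. Put $\theta=\kappa/\ell$. In both cases, admissibility implies
$$\delta\le\kappa\le\theta\le1,\qquad\varepsilon/\ell\le\kappa\sqrt\theta.$$

For smooth $G$ on $M$, stationarity gives
$$0=\int\mathcal L(\chi^2G)\,d\nu=\langle\hat BG\rangle+\delta\int\hat R(\chi^2G)\,d\nu+\frac\varepsilon2\sum_k\int\partial_k^2(\chi^2G)\,d\nu.$$
Apply (4) with $\varphi=\partial_k(\chi^2G)$. For admissible $\kappa$ we obtain
$$|\langle\hat BG\rangle|\le\sqrt\theta\sum_k\|\kappa\,\partial_kG\|+C\theta\|G\|+\delta\langle|\hat RG|\rangle. \tag{10}$$

**Proposition 8.** *If $K$ is a sufficiently large constant, then $\langle\Psi_\kappa\rangle\le C\kappa/\ell$ for every admissible $\kappa$.*

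*Proof.* Let $p=\langle\Psi\rangle>0$. For $V$ in $\mathcal V_1,\dots,\mathcal V_m$, put $u_V=y_V/S$ and $t_V=\|u_V\|/\sqrt p$. Then $\sum_Vt_V^2=1$. Set
$$\sigma=\sqrt{\theta/p}+1/K.$$

Suppose $V=[e_k,U]$ is the first member of a chain. Then $y_V=\kappa\partial_ky_U$ and $S^2\ge y_U^2+y_V^2$. Lemma 6 gives $\|u_V\|^2\le C\theta$, so
$$t_V\le C\sigma. \tag{11}$$

Now let $V$ and $V'=[B,V]$ be consecutive members of a chain. We use the mixed term $G=u_Vu_{V'}$, as in hypocoercivity [Vi]. By (7), $|\hat B(S^2)|\le Ch^2$ and $\kappa|\partial_k(S^2)|\le CSh$. Since $\hat By_V=y_{V'}$, it follows that
$$\hat BG\ge u_{V'}^2-C|u_V|\sqrt\Psi,\qquad|G|+\kappa|\partial_kG|\le C\Psi.$$
Also $|\hat RG|\le C\Psi/h$. So $\delta|\hat RG|\le C\Psi/K$, by (7) and (9). In the scalar case, (8) gives $|\hat RG|\le C\Psi$, and the same bound follows from $\delta\le1/K$.

Insert these estimates into (10), and use $\|\Psi\|\le\sqrt p$:
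$$\|u_{V'}\|^2\le C\|u_V\|\sqrt p+C\sqrt{\theta p}+Cp/K.$$
Dividing by $p$ gives
$$t_{V'}^2\le C(t_V+\sigma). \tag{12}$$

There are finitely many chains, each of fixed length. If $\sigma$ were small enough, (11) and (12) would contradict $\sum t_V^2=1$. Hence $\sigma\ge\sigma_0$, for a constant $\sigma_0\in(0,1]$ independent of $K$. Fix $K=2/\sigma_0$. Then $p\le4\theta/\sigma_0^2$. ∎

**Lemma 9.** *Outside the scalar case, $\delta\langle1/S\rangle\le C\theta$ for every admissible $\kappa$.*

*Proof.* Every $\kappa'\in[\kappa,\ell]$ is admissible, and $\Psi_{\kappa'}\ge\frac12$ on $\{|b|\le c_0\kappa'^m\}$. By Proposition 8,
$$\langle\mathbf 1_{\{|b|\le c_0\kappa'^m\}}\rangle\le C\kappa'/\ell.$$
This is trivially true for $\kappa'>\ell$ as well. Hence $\langle\mathbf 1_{\{S\le s\}}\rangle\le Cs^{1/m}/\ell$ for all $s\ge c_0\kappa^m$. Since $S\ge c_0\kappa^m$ and $m\ge2$,
$$\langle1/S\rangle=\int_{c_0\kappa^m}^\infty s^{-2}\langle\mathbf 1_{\{S\le s\}}\rangle\,ds\le C\kappa^{1-m}/\ell.$$
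Now use $\delta\le\kappa^m$. ∎

## 5. The shear

Put $a=P_Y=\xi\cdot Yx$ and $a_k=\partial_ka=\xi\cdot Ye_k$. By (A2) and (3), $\hat Ba=-b$, and each $\hat Ba_k$ is a fixed linear combination of $\partial_1b,\dots,\partial_rb$.

For admissible $\kappa$ and $T\ge1$, form the vector
$$z=\Big(a,\ Tb,\ (\kappa a_k)_{k\le r},\ (Ty_V)_{V\in\mathcal V_1,\dots,\mathcal V_m}\Big).$$
The first two entries are the rescaled shear pair, and the others regularize it. Write
$$|z|^2=a^2+T^2b^2+g^2,\qquad \beta=\frac{T^2b^2}{|z|^2},\qquad\Xi=\frac{g^2}{|z|^2},$$
where $g\ge0$ is the norm of the remaining entries.

**Proposition 10.** *We have $\langle\Xi\rangle\le C\theta$ and $\langle2\beta^2-\beta\rangle\le CT\theta$.*

*Proof.* The first bound follows from Proposition 8 and Lemma 6, because
$$\Xi\le\Psi+\sum_k\frac{\kappa^2a_k^2}{a^2+\kappa^2a_k^2}.$$

For the second, we apply (10) to
$$F=\frac{Tab}{|z|^2}.$$
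As a function of $z$, it satisfies $|F|\le\frac12$ and $|\nabla_zF|\le C/|z|$.

By (7), and because $a_k$ does not depend on $x$, we have $\kappa|\partial_kz|\le Cg$. Thus $\kappa|\partial_kF|\le C\sqrt\Xi$, and so $\|\kappa\partial_kF\|\le C\sqrt\theta$.

Next, $|\hat Rz|\le CT$ and $|z|\ge TS$, so $|\hat RF|\le C/S$. Lemma 9 gives $\delta\langle|\hat RF|\rangle\le C\theta$. In the scalar case, (8) gives $|\hat Rz|\le C|z|$, and the same bound follows from $\delta\le\theta$.

Therefore (10) yields $|\langle\hat BF\rangle|\le C\theta$.

It remains to compute $\hat BF$. We have $\kappa|\hat Ba_k|\le Ch\le Cg$ and $T|\hat By_V|\le Cg$. Hence $\hat B|z|^2=-2ab+O(g^2)$. Using $a^2/|z|^2\le1-\beta$, we get
$$-T\hat BF=\beta-2\beta\frac{a^2}{|z|^2}+O(T\Xi)\ge2\beta^2-\beta-CT\Xi.$$
Averaging gives the second bound. ∎

**Proof of Theorem 4.** Let $\kappa$ be the smallest number satisfying the lower bounds in (9):
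$$\kappa=\max\big\{(\varepsilon^2/\ell)^{1/3},\,(K\delta)^{1/m}\big\},$$
or $\kappa=(\varepsilon^2/\ell)^{1/3}$ in the scalar case. We claim that, for small $\delta$,
$$\ell^{d+1}\le C\kappa. \tag{13}$$

Suppose not. Then along some sequence in the family, $\delta\to0$ and $\tau:=\kappa/\ell^{d+1}\to0$. By tightness we may assume $\mu\to\mu_0$ weakly. Put
$$T=\tau^{-2/3}\ell^{-d},\qquad\kappa'=\tau^{1/(3d)}\ell.$$
Eventually $T\ge1$ and $\kappa\le\kappa'\le\ell$, so both $\kappa$ and $\kappa'$ are admissible. Since $T\theta=\tau^{1/3}$, Proposition 10 applied with $\kappa$ and $T$ gives
$$\limsup\,\langle2\beta^2-\beta\rangle\le0. \tag{14}$$

Define a continuous function $w\ge0$ by
$$w(x)^2=\min_{|\xi|=1}\sum_{j=1}^d\sum_{V\in\mathcal V_j}P_V(x,\xi)^2.$$
It vanishes exactly where the determinant of this quadratic form in $\xi$ vanishes. That determinant is a polynomial in $x$, and it is nonzero by the definition of $d$. So $\mu_0(w=0)=0$ by Lemma 7.

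Consequently the three sets
$$\{w\le\tau^{1/6}\},\qquad\{\Psi_{\kappa'}\ge\tfrac12\},\qquad\{\Xi\ge\sqrt\theta\}$$
have $\chi^2\nu$-measure tending to zero. For the first, use the portmanteau theorem. For the other two, use Propositions 8 and 10, noting that $\theta\le\tau$.

Outside these sets,
$$T|b|\ge Th_{\kappa'}\ge T\kappa'^{\,d}w\ge\tau^{-1/6}.$$
Since $|a|\le C$, there we also have
$$1-\beta=\frac{a^2}{|z|^2}+\Xi\le C\tau^{1/3}+\sqrt\theta\to0.$$
Hence $\liminf\langle2\beta^2-\beta\rangle\ge\frac12$. This contradicts (14) and proves (13).

In the scalar case, (13) gives $\ell\le C\varepsilon^{2/(3d+4)}$. In general it gives
$$\ell\le C\max\big\{\varepsilon^{2/(3d+4)},\,\delta^{1/(m(d+1))}\big\}=C\delta^{1/(m(d+1))},$$
because $\varepsilon\le\delta\le1$ and $2m(d+1)\ge3d+4$. Substituting into (2) proves both bounds for small $\delta$. ∎

## 6. Applications

### Proof of Theorem 1

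Take $H=|x|^2$, $Y=I$, $R=-Ax$ and $\delta=\varepsilon$. Euler's identity gives $[B,Y]=B-2B=-B$. So (A1) and (A2) hold.

A bracket with $i$ letters $B$ and $j$ noise letters is homogeneous of degree $1+i-j$, and vanishes if this number is negative. Thus (H1) says that the constant brackets span $\mathbb R^n$. For two constant brackets $u,v$, we have $[u,[v,B]]=2B(u,v)$. By (H2), these vectors span $\mathbb R^n$. This proves (A3), with $d=m=2$ when the $e_k$ span.

In a constant bracket, replace every $B$ by $B-\varepsilon Ax$. All new terms have negative degree, so the bracket is unchanged. Hence (1) satisfies the parabolic Hörmander condition for every $\varepsilon$.

For each integer $j\ge1$, the generator sends $|x|^{2j}$ to at most $\varepsilon(C_j-c_j|x|^{2j})$. This gives non-explosion, existence of stationary measures, and moment bounds uniform in $\varepsilon$. Also $\operatorname{div}X=-\varepsilon\operatorname{tr}A$. So (A4) holds.

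By hypoellipticity the semigroup is strong Feller, so distinct ergodic measures have disjoint supports. Every noiseless trajectory tends to $0$, so $0$ lies in the support of every stationary measure. The stationary measure is therefore unique, and Theorem 4 applies. ∎

Below we use the following observation. If constant fields $u,v$ lie in the Lie algebra of (H1), then so does $B(u,v)$.

### Navier–Stokes: proof of Corollary 2(a)

The state space consists of real divergence-free velocity fields with wave vectors in the truncation set. Here $A=-\Delta$, and $B(u)$ is the $L^2$ projection of $-u\cdot\nabla u$ onto this space.

The complexified state space is the sum of the spaces $E_k=\{ve^{ik\cdot y}:v\cdot k=0\}$. When $k=p+q$ lies in the truncation set,
$$2B(ve^{ip\cdot y},we^{iq\cdot y})=-i\,\Pi_k\big[(v\cdot q)w+(w\cdot p)v\big]e^{ik\cdot y},$$
where $\Pi_k$ is the projection onto $k^\perp$. Energy is conserved. Since the zero mode is absent, $DB(u)$ has zero diagonal blocks, so $\operatorname{div}B=0$.

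Call $(p,q)$ a *good pair* if $p$ and $q$ are not parallel and $|p|\ne|q|$. For a good pair, $B(E_p,E_q)$ spans $E_{p+q}$. This is the standard computation of [EM, Ro], which we recall. Let $\mathbf n$ be a unit normal to $p$ and $q$ in $\mathbb R^3$, and put $s=\mathbf n\cdot(p\times q)\ne0$.

- For $v=\mathbf n\times p$ and $w=\mathbf n\times q$, the square bracket equals $s\,\mathbf n\times(q-p)$. Its inner product with $\mathbf n\times k$ is $s(|q|^2-|p|^2)\ne0$. So its projection is a nonzero multiple of $\mathbf n\times k$.
- In three dimensions, $v=\mathbf n\times p$ and $w=\mathbf n$ give $s\mathbf n$.

Every retained $k$ is the sum of a good pair of retained vectors. By symmetry it suffices to treat $k_1\ge k_2\ge k_3\ge0$, with $k_3=0$ in two dimensions:

| $k$ | $p$ | $q$ |
|---|---|---|
| $(1,0,0)$ | $(1,1,0)$ | $(0,-1,0)$ |
| $(1,1,0)$ | $(2,1,0)$ | $(-1,0,0)$ |
| $(2,0,0)$ | $(2,1,0)$ | $(0,-1,0)$ |
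| $(k_1,0,0)$ with $k_1\ge3$ | $(1,1,0)$ | $(k_1-1,-1,0)$ |
| all other $k$ | $(1,0,0)$ | $(k_1-1,k_2,k_3)$ |

This proves (H2).

Now suppose the modes with $|k|^2\le2$ are forced. The last row generates $(2,1,0)$, and the third row then generates $(2,0,0)$. In the last two rows, both $p$ and $q$ are shorter than $k$. Induction on $|k|$ gives (H1). Theorem 1 now gives all the assertions. ∎

Smaller hypoelliptic sets of forced modes are given in [EM, Ro].

### Lorenz 96: proof of Corollary 2(b)

Here $A=I$ and $B_j(x)=(x_{j+1}-x_{j-2})x_{j-1}$ for $j\in\mathbb Z/n\mathbb Z$. We may assume that coordinates $1$ and $2$ are forced. For $n\ge4$, the coordinate vectors $\mathsf u_j$ satisfy $2B(\mathsf u_{j-2},\mathsf u_{j-1})=-\mathsf u_j$. This gives (H1) and (H2). It remains to show that $d=1$ is a depth.

*Step 1: the spectrum at the equilibrium $\mathbf 1=(1,\dots,1)$.* The matrix $L=DB(\mathbf 1)$ acts by $(Ly)_j=y_{j+1}-y_{j-2}$. Its eigenvectors are $(\omega^j)_j$ with $\omega^n=1$, and its eigenvalues are $\omega-\omega^{-2}$. Their real parts lie in $[-2,9/8]$.

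A nonzero eigenvalue $\eta$ has multiplicity at most two. Indeed, suppose all three roots of $\omega^3-\eta\omega^2-1$ have modulus one. Then $\bar\eta$ is the sum of their reciprocals, which is zero. It follows that an eigenvector of $L^{\mathsf T}$ with nonzero eigenvalue is a combination of at most two Fourier vectors. So it cannot vanish at both $j=1$ and $j=2$.

Fix an $n$-th root of unity $\omega$ closest to $-1$, and put $\eta=\omega-\omega^{-2}$. We claim that
$$k\eta\ \ (k\ge2)\quad\text{and}\quad-k\eta\ \ (k\ge1)\quad\text{are not eigenvalues of }L. \tag{15}$$
For $n\ne5$ this holds because $\operatorname{Re}\eta<-9/8$. For $n=5$, the real parts of the eigenvalues are $0$ and $\pm\sqrt5/2$, and $\operatorname{Re}\eta=-\sqrt5/2$. So only $-\eta$ needs checking. Its modulus is $2\sin(\pi/5)$, while the eigenvalues with positive real part have modulus $2\sin(2\pi/5)$.

*Step 2: a complex trajectory.* We solve $\eta s\,x'(s)=B(x(s))$ by a series $x(s)=\mathbf 1+\sum_{k\ge1}x^{(k)}s^k$ with $x^{(1)}_j=\omega^j$. The recursion is
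$$(k\eta-L)x^{(k)}=\sum_{0<i<k}B(x^{(i)},x^{(k-i)}).$$
By (15), the inverses $(k\eta-L)^{-1}$ are uniformly bounded for $k\ge2$. The series therefore converges near $0$, by comparison with the Catalan recursion. Shift symmetry gives $x^{(k)}_{j+1}=\omega^kx^{(k)}_j$.

With $s=e^{\eta t}$, this is a trajectory of $B$. Its adjoint equation $\dot\xi=-DB(x)^{\mathsf T}\xi$ reads
$$\eta s\,\xi_j'=\xi_{j+2}x_{j+1}-\xi_{j-1}x_{j-2}-\xi_{j+1}(x_{j+2}-x_{j-1}). \tag{16}$$

*Step 3: a contradiction.* Suppose $\mathcal D_1(x)\ne\mathbb R^n$ for every real $x$. The relevant minors are polynomials, so the rank is also deficient at every complex $x$. Along (16), the $i$-th time derivative of $\xi_j$ is $\xi\cdot\operatorname{ad}_B^i\mathsf u_j$. Hence, near a small $s_0\ne0$, equation (16) has nonzero solutions with $\xi_1$ and $\xi_2$ constant.

The space of such solutions is invariant under analytic continuation around $s=0$, so it contains an eigenvector of the monodromy. Since $s=0$ is a regular singular point [CL, Chapter 4], this solution has the form
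$$\xi(s)=s^\rho\sum_{k\ge0}\xi^{(k)}s^k,\qquad\xi^{(0)}\ne0,\qquad(\rho\eta+L^{\mathsf T})\xi^{(0)}=0.$$

If $\rho\ne0$, constancy of $\xi_1$ and $\xi_2$ forces $\xi^{(0)}_1=\xi^{(0)}_2=0$. This is impossible by Step 1. So $\rho=0$, and $L^{\mathsf T}\xi^{(0)}=0$ says that $\xi^{(0)}_{j+3}=\xi^{(0)}_j$.

By (15), the higher coefficients are uniquely determined by
$$(k\eta+L^{\mathsf T})\xi^{(k)}=-\sum_{i=1}^kDB(x^{(i)})^{\mathsf T}\xi^{(k-i)}.$$
Direct substitution for $k=1$, and induction using shift symmetry, give
$$\xi^{(1)}_j=\xi^{(0)}_{j-1}\omega^j,\qquad\xi^{(k)}_{j+3}=\omega^{3k}\xi^{(k)}_j.$$

Since $\xi_1$ and $\xi_2$ are constant, the first formula gives $\xi^{(0)}_0=\xi^{(0)}_1=0$. Thus $\xi_1\equiv0$, and the second formula gives $\xi_4\equiv0$. Equation (16) with $j=2$ now becomes $\xi_3(x_4-x_1)\equiv0$. But $x_4-x_1=\eta\omega^3s+O(s^2)$ is not identically zero, so $\xi_3\equiv0$. The first formula then gives $\xi^{(0)}_2=0$.

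Hence $\xi^{(0)}=0$, a contradiction. So $d=1$, and Theorem 1 gives $\alpha=3/7$. ∎

### Sabra: proof of Corollary 2(c)

On $\mathbb C^N$, with $u_j=0$ for $j\notin\{1,\dots,N\}$, the model has $(Au)_j=k_j^2u_j$ and
$$B_j(u)=i\big(c_1k_{j+1}u_{j+2}\bar u_{j+1}+c_2k_ju_{j+1}\bar u_{j-1}-c_3k_{j-1}u_{j-1}u_{j-2}\big).$$
Here $k_j=2^j$, and $c_1,c_2,c_3$ are nonzero real numbers with sum zero. This last condition gives energy conservation. Since $B_j$ does not involve $u_j$, we have $\operatorname{div}B=0$.

For $N\ge3$, the polynomials $B_j$ and $\bar B_j$ are nonzero, and no two of them share a monomial. They are therefore linearly independent, which is (H2).

Let $u$ lie in shell $j-2$ and $v$ in shell $j-1$. Then $B(u,v)$ is supported on shells $j-3$ and $j$, and its $j$-th component takes every complex value. Induction on $j$ gives (H1), and Theorem 1 applies. ∎

### Langevin dynamics: proof of Theorem 3

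Let $U_J$ be the top homogeneous part of $U$, and put $L=\Theta^{1/J}\ge1$. Substitute $q=L\tilde q$, $p=L^{J/2}\tilde p$ and $\tilde t=L^{J/2-1}t$. Dropping the tildes, we obtain
$$dq=p\,dt,\qquad dp=-\nabla U^{(L)}(q)\,dt-\varepsilon p\,dt+\sqrt{2\varepsilon}\,dW,$$
where $U^{(L)}(q)=L^{-J}U(Lq)$ and $\varepsilon=\gamma L^{1-J/2}$.

Take $\delta=1/L\ge\varepsilon$ and $B=(p,-\nabla U_J)$. The coefficients of $U^{(L)}-U_J$ are $O(\delta)$, so the drift is $B+\delta R$ with $R$ as in (A4). Its divergence is $-N\varepsilon$. One bracket with the drift produces all the $q$-directions, so the parabolic Hörmander condition holds.

The Gibbs measures, proportional to $\exp(-|p|^2/2-U^{(L)}(q))$, are stationary and have uniformly bounded moments. They are ergodic, because they have full support and the semigroup is strong Feller. The energy is a Lyapunov function, so there is no explosion. Thus (A4) holds.

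Condition (A1) holds with $H=|p|^2/2+U_J$. By Euler's identity, (A2) holds with
$$Y(q,p)=\frac{1}{J-2}\,(2q,\,Jp).$$

For (A3), compute
$$[\partial_{p_i},B]=\partial_{q_i},\qquad[B,\partial_{q_i}]=(0,\nabla\partial_{q_i}U_J).$$
Let $q_*$ minimize $U_J$ on the unit sphere. The function $U_J(q)-U_J(q_*)|q|^J$ is nonnegative and vanishes at $q_*$. So the Hessian of $U_J$ at $q_*$ is positive definite, and we may take $d=1$.

Bracketing $B$ with $J-1$ of the fields $\partial_{q_i}$ uses $J-1$ noise letters. It gives the constant fields $(0,-\nabla\partial^{\mathbf i}U_J)$, for all multi-indices with $|\mathbf i|=J-1$. These span the $p$-directions. Otherwise $v\cdot\nabla U_J\equiv0$ for some $v\ne0$, contradicting $v\cdot\nabla U_J(v)=JU_J(v)>0$. So we may take $m=J-1$.

For large $L$, Theorem 4 bounds the rescaled exponent below by $c\varepsilon L^{1/(J-1)}$. Multiplying by $L^{J/2-1}$ gives
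$$\lambda\ge c\gamma L^{1/(J-1)}=c\gamma\,\Theta^{1/(J(J-1))}.\qquad∎$$
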